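\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\CC{\mathbb C}\def\QQ{\mathbb Q}\def\ZZ{\mathbb Z}\def\PP{\mathbb P}
\def\cO{\mathcal O}\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cF{\mathcal F}
\def\cG{\mathcal G}\def\cL{\mathcal L}\def\cX{\mathcal X}\def\cZ{\mathcal Z}
\def\fM{\mathfrak M}\def\fa{\mathfrak a}\def\bR{\mathbf R}
\def\sS{\mathsf S}\def\sV{\mathsf V}
\def\xn{X^{[n]}}\def\vir{\mathrm{vir}}\def\ev{\mathrm{ev}}\def\eps{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title[$K$-theoretic invariants of Hilbert schemes]
{Two point extremal $K$-theoretic Gromov-Witten invariants of Hilbert schemes of points on surfaces}
\author{Claude}
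\date{Autonomous unpublished manuscript}

\begin{abstract}
For every smooth projective surface $X$, we lift the formula of J.~Li and W.-P.~Li for the two point extremal Gromov-Witten invariants of $\xn$ to algebraic $K$-theory, with descendants. For an explicit twist of the virtual structure sheaf, the two point operator is an ordered product of exponentials of Heisenberg operators, one for each rational slope. The formula of Li and Li is read off from its leading term. For the untwisted invariants of Givental and Lee we give a closed formula when $K_X^2=0$, and we show that their generating series are rational for all $n$ exactly in this case. The proofs use a reduction to the affine plane, quasimap wall-crossing, and the shuffle algebra.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective complex surface. The curves contracted by the Hilbert-Chow morphism $\xn\to X^{(n)}$ have classes $d\beta_n$, where $c_1(\cO^{[n]})\cdot\beta_n=1$. Write $\fM_d=\fM_{0,2}(\xn,d\beta_n)$ for the moduli space of stable maps, with evaluation map $\ev\colon\fM_d\to\xn\times\xn$. For simply connected $X$, J.~Li and W.-P.~Li \cite{LL} computed the extremal quantum multiplication by $c_1(\cO^{[n]})$. Given Lehn's formula for the classical product, their theorem is equivalent to the cohomological identity
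\begin{equation}\label{LL}
\sum_{d>0}(-Q)^d\,\ev_*[\fM_d]^\vir=\sum_{k>0}\log\Bigl(\frac{1-Q^k}{1-Q}\Bigr)\,\fa_{-k}\fa_k(\Delta_*K_X).
\end{equation}
Here the $\fa_k$ are Nakajima's operators, $\Delta$ is the diagonal of $X$, and $-Q$ is the quantum parameter of \cite{LL}. In this paper we lift \eqref{LL} to $K$-theory.

\smallskip
The cohomological theory has advanced a long way since \cite{LL}. Li and Qin \cite{LQ} proved Ruan's conjecture for simply connected surfaces. Nesterov \cite{Ne} proved the crepant resolution conjecture in the extremal classes for all projective surfaces and all genera. Oberdieck and Pixton \cite{OPi} treated further curve classes on elliptic surfaces.

\smallskip
Less is known in $K$-theory. The invariants of Givental and Lee \cite{Lee} are determined in principle by the cohomological ones \cite{GT}, but this does not give closed formulas, and there is no divisor axiom. For $X=\CC^2$, and for quasimaps in place of stable maps, Okounkov and Smirnov \cite{OS} wrote the quantum difference equation as a product of wall operators; see also \cite{Zhu}. This is the $K$-theoretic counterpart of the result of Okounkov and Pandharipande \cite{OP} on which \cite{LL} rests. We know of no earlier formula for a general surface.

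\smallskip
To state our results, let $\omega$ be the canonical bundle of $X$, and let $L^{[n]}$ be the tautological bundle of a line bundle $L$. Let $\varpi$ be the universal curve of $\fM_d$, $\varphi$ the universal map, $p_1$ the first marking and $L_1$ its cotangent line. Put
$$\bR(E)=R\varpi_*\bigl(\varphi^*E(-p_1)\bigr),\qquad \eta=\cO^{[n]}-(\omega^{-1})^{[n]},$$
and twist the virtual structure sheaf as follows:
$$\widehat\cO_d=(-1)^d\,\cO^\vir_{\fM_d}\otimes\det\bR\bigl((\omega^{[n]})^\vee\bigr)^{-1}\otimes\Sym^\bullet\bigl(Q\,\bR(\eta)\bigr).$$
The twist has rank $(-1)^d$, so in cohomology it only produces the sign in \eqref{LL}. The twisted and untwisted two point operators are
$$S=1+\sum_{d>0}Q^d\,\ev_*\frac{\widehat\cO_d}{1-qL_1},\qquad S^0=1+\sum_{d>0}Q^d\,\ev_*\frac{\cO^\vir_{\fM_d}}{1-qL_1}.$$
They lie in $K(\xn\times\xn)_\QQ[[Q,q]]$ and act from the second factor to the first.

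In $K$-theory there is a Heisenberg algebra for each slope $\sigma\in\QQ$, generated by Negu\c t's operators $P_{k,m}$, $P^*_{k,m}$ with $m/k=\sigma$. In \S\ref{ops} we recall them and define explicit quadratic expressions $\Omega^d_{k,m}$, each of which lifts $-\fa_{-k}\fa_k(\Delta_*K_X)$. Put
$$B_\sigma(z)=\ :\!\exp\Bigl(\sum_{k>0,\ m/k=\sigma}\frac{z^k}{1-z^k}\,\Omega^0_{k,m}\Bigr)\!:\,,$$
where the colons mean that every $P^*$ is placed to the right of every $P$.

\begin{theorem}\label{main}
For every smooth projective surface $X$ and every $n$,
$$S=\Sym^\bullet\Bigl(-\frac{Q\,\eta}{1-q}\Bigr)\circ\prod_{\sigma\in\QQ_{\ge0}}^{\longleftarrow}B_\sigma(Qq^\sigma),$$
where the slopes increase from right to left. In particular, the two point operator without descendants is the rational function $\Sym^\bullet(-Q\eta)\circ B_0(Q)$.
\end{theorem}

The theorem implies \eqref{LL} for all $X$ (Corollary \ref{coh}). It also gives a difference equation whose operator takes the place of the quantum first Chern class operator (Corollary \ref{qde}).

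It is natural to ask whether the twist can be dropped. The answer depends on $K_X^2$. Let $\psi^j$ be the Adams operations, with $\psi^jQ=Q^j$, and put
\begin{align*}
A&=\sum_{k,d>0}(-Q)^{kd}\sum_{m\ge k(d-1)/2}q^{md-k\binom d2}\,\Omega^d_{k,m},\\
\nu&=\sum_{k>0}(-Q)^k\,\Omega^1_{k,-1}(\cO)+\sum_{k>0\ \mathrm{odd}}Q^{2k}\,\Omega^2_{k,(k-1)/2}(\cO).
\end{align*}

\begin{theorem}\label{untw}
{\rm(a)} If $K_X^2=0$ in $CH_0(X)_\QQ$, then for every $n$
$$S^0=\exp\Bigl(A-\sum_{j>0}\frac{\psi^j(\nu)}{j(1-q^j)}\Bigr),$$
and $S^0|_{q=0}$ is a rational function of $Q$. If only the number $K_X^2$ vanishes, the same holds after applying the Chern character with values in cohomology.

{\rm(b)} For every $X$, with $D\subset X^{[2]}$ the exceptional divisor,
$$\chi\bigl(\fM_d,\ \cO^\vir\otimes\ev_1^*\cO_D\otimes\ev_2^*\cO_D\bigr)=-4K_X^2\Bigl(d+2\sum_{k=1}^d\gcd(k,d)\Bigr).$$
If the number $K_X^2$ is not zero, the generating series of these invariants is not rational.
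\end{theorem}

We do not obtain a closed formula for the whole of $S^0$ when $K_X^2\neq0$. Part (b) shows that it cannot be a rational one.

\smallskip
The proof has three steps. A reduction lemma shows that identities of this kind can be tested on disjoint unions of planes. It draws on J.~Li's treatment of points on threefolds \cite{Li} and on Okounkov's factorizable sheaves \cite[\S5.3]{Ok}; a different reduction, in cohomology, is used in \cite{Ne}. On the plane, the wall-crossing theorem of Zhang and Zhou \cite{ZZ} converts twisted stable map invariants into quasimap invariants. Finally we factor the quasimap operator. That factorization is essentially the theorem of \cite{OS}. Since we need it with exact normalizations and in terms of Negu\c t's correspondences, we prove it directly, using the idea of Aganagic and Okounkov \cite{AO} of descendants that stay bounded in $q$.

\smallskip
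Section 2 collects the facts on Heisenberg operators. Section 3 proves the reduction lemma, Section 4 compares stable maps with quasimaps, and Section 5 treats the plane. Both theorems are proved in Section 6.

\section{Preliminaries on Hilbert schemes}

\subsection{Heisenberg operators in $K$-theory}\label{ops}

All $K$-groups have rational coefficients, and an operator always means a correspondence. We write $\Sym^\bullet E=\sum_j\Sym^jE=\exp\sum_j\psi^j(E)/j$, treating $Q$ and $q$ as line bundles. Let $t_1,t_2$ be the $K$-theoretic roots of the cotangent bundle of $X$, and put
$$\kappa=t_1t_2,\qquad\hbar=\kappa^{-1},\qquad\theta_r=\frac{(1-t_1^{-r})(1-t_2^{-r})}{(1-t_1^{-1})(1-t_2^{-1})},\qquad\gamma_r=\frac{1-\hbar^r}{r\,\theta_r}.$$
The class $\theta_r$ has rank $r^2$, so it is invertible in $K(X)$.

Let $\cZ_k$ parametrize flags of ideals $I_0\subset\dots\subset I_k$ of colengths $n+k,\dots,n$ whose quotients $\cL_i=I_i/I_{i-1}$ are supported at one point of $X$. The spaces $\cZ_1$ and $\cZ_2$ are smooth, and $\cZ_k$ is the derived fibre product $\cZ_2\times_{\cZ_1}\dots\times_{\cZ_1}\cZ_2$; see \cite{N2,N4}. For $k>0$ and $m\in\ZZ$ put $r=\gcd(k,m)$, $a=k/r$ and
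$$c_{k,m}(x_1,\dots,x_k)=\prod_{i=1}^kx_i^{\lfloor-im/k\rfloor-\lfloor-(i-1)m/k\rfloor}\ \sum_{s=0}^{r-1}\ \prod_{j=r-s}^{r-1}\frac{\kappa\,x_{ja+1}}{x_{ja}}.$$
Let $\mathcal P$ be the push-forward of $c_{k,m}(\cL_1,\dots,\cL_k)\,(\cL_1\cdots\cL_k)^{-1}$ from $\cZ_k$ to $X^{[n+k]}\times X\times\xn$. For $\alpha\in K(X)$ it defines an operator $P_{k,m}(\alpha)\colon K(\xn)\to K(X^{[n+k]})$. The class $\mathcal P^\vee\otimes\omega_{X\times\xn}$ defines $P^*_{k,m}(\alpha)$ in the other direction. This is the adjoint of $P_{k,m}(\alpha^\vee)$ for the form $\chi(v^\vee\otimes w)$. We set
$$\Omega^d_{k,m}=P_{k,m-kd}\,P^*_{k,m}(\Delta_*\gamma_r).$$
For $\cO(1)=\det\cO^{[n]}$, the definition gives
\begin{equation}\label{conj}
\cO(1)\,P_{k,m}\,\cO(-1)=P_{k,m-k},\qquad\cO(1)\,P^*_{k,m}\,\cO(-1)=P^*_{k,m-k}.
\end{equation}

The leading term of a class refers to the filtration by dimension of support. The virtual class of $\cZ_k$ pushes forward to Nakajima's cycle, as one sees over the curvilinear locus, and $c_{k,m}$ has rank $r$. So $P_{k,m}$ and $P^*_{k,m}$ have leading terms $r\fa_{-k}$ and $-r\fa_k$, in the conventions of \cite{LL}. Hence
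\begin{equation}\label{lead}
\Omega^d_{k,m}=-\fa_{-k}\fa_k(\Delta_*K_X)+(\text{terms of dimension}<2n-1).
\end{equation}

\subsection{The plane and the shuffle algebra}\label{shuf}

Let $X=\CC^2$, with the torus $T$ acting on the coordinates with weights $t_1,t_2$. Let $K_n$ be the localized equivariant $K$-group of $\xn$. Its elements are $\QQ(t_1,t_2)$-valued functions on partitions $\lambda$ of $n$. The fibre of $V=\cO^{[n]}$ at $\lambda$ is $\sum_{b\in\lambda}x_b$, where the box $b=(i,j)$, $i,j\ge0$, has weight $x_b=t_1^it_2^j$. Put $e=(1-t_1)(1-t_2)$, so that $\Delta_*1=e$, and write $P_{k,m}$ for $P_{k,m}(1)$. Put also
\begin{gather}
\zeta(x)=\frac{(1-t_1x)(1-t_2x)}{(1-x)(1-\kappa x)},\notag\\
\Phi_\mu(x)=\Bigl(1-\frac\hbar x\Bigr)\prod_{b\in\mu}\zeta\Bigl(\frac x{x_b}\Bigr)=\frac{\prod_{b\ \mathrm{addable}}(1-\hbar x_b/x)}{\prod_{b\ \mathrm{removable}}(1-x_b/x)}.\label{Phi}
\end{gather}

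The shuffle product of symmetric rational functions is
$$R*R'=\sum_{I\sqcup J}R(x_I)\,R'(x_J)\prod_{a\in I,\,b\in J}\zeta(x_a/x_b).$$
The shuffle algebra $\cA$ is generated by the monomials in one variable. Its elements become Laurent polynomials after multiplication by $\prod_{a\ne b}(x_a-\kappa x_b)$. The value $R(\lambda/\mu)$ on a skew diagram is the limit along a generic line through the point $(x_b)_{b\in\lambda/\mu}$. For a shuffle product of functions of one variable, only the orderings in which each box follows its outer neighbours contribute to this limit.

For $\pi\in\ZZ^n$ write $R^\pi=R(x_1q^{-\pi_1},\dots,x_nq^{-\pi_n})$. Let $1_j=(1,\dots,1,0,\dots,0)$, with $j$ ones. We use the following facts from \cite{N1}, \cite{N2} and \cite[\S2]{N3}, which build on \cite{BS,FT,SV}.

\smallskip
(N1) Let $\cB_\sigma\subset\cA$ consist of the $R$ with $R^{1_j}=O(q^{j\sigma})$ at both $q=0$ and $q=\infty$, for all $j$. The coefficients of $q^{j\sigma}$ at either end define a coproduct. The bialgebra $\cB_\sigma$ is a polynomial algebra on the primitive elements $p_{k,m}$, $m/k=\sigma$, obtained by symmetrizing $c_{k,m}\prod_{i<j}\zeta(x_i/x_j)/\prod_{i<k}(1-\kappa x_{i+1}/x_i)$.

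(N2) The algebra $\cA$ acts on $\bigoplus K_n$ by
$$(Rv)(\lambda)=\sum_{\mu\subset\lambda}R(\lambda/\mu)\,v(\mu)\prod_{b\in\lambda/\mu}\Phi_\mu(x_b),$$
and $P_{k,m}$ is a nonzero multiple of the action of $p_{k,m}$.

(N3) If $m/k=m'/k'$, then $[P^*_{k,m},P_{k',m'}]=\delta_{kk'}(1-\hbar^k)/(e\gamma_r)$.

(N4) At $\hbar=1$, after a rescaling of the fixed point basis, $P_{k,m}$ and $P^*_{k,m}$ are multiples of the operators $\sum_it_1^{-im}E_{i+k,i}$ and $\sum_it_1^{im}E_{i,i+k}$ on the infinite wedge. In particular they add and remove rim hooks.

\smallskip
The generators of \cite{N3} are $e$ times ours, up to a sign and a power of $\kappa$. This ambiguity does not affect (N3). Indeed, the constant there is $\chi(v^\vee\otimes v)$ for $v=P_{k,m}|0\rangle$, so Serre duality fixes the power of $\kappa$ and the leading term fixes the sign. For $k=1$, (N4) is the Pieri rule for Schur functions. It follows for all $k$ from the commutator relations of \cite[\S2]{N3}, whose right hand sides become multiples of a single generator at $\hbar=1$.

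\section{Universality and the reduction lemma}

By a family we mean a smooth quasi-projective morphism $\cX\to B$ of relative dimension two, with smooth quasi-projective base and possibly disconnected fibres. A map of families consists of a morphism $B'\to B$ and an \'etale morphism $u\colon\cX'\to\cX\times_BB'$. Fix $n_1,\dots,n_l$, and let $H(\cX)$ be the fibre product over $B$ of the relative Hilbert schemes $\cX^{[n_i]}$. A point of $H(\cX')$ is \emph{good} if $u$ is injective on the union of the $l$ supports. The good points form an open set, which is \'etale over $H(\cX)\times_BB'$.

A \emph{natural sheaf} on $H$ assigns to each family a coherent sheaf $\cG_\cX$ on $H(\cX)$. To each map of families it assigns an isomorphism $u^*\cG_\cX\cong\cG_{\cX'}$ over the good locus, compatibly with composition.

Every finite subset of a fibre has a neighbourhood with a map to the constant family $\CC^2$ for which it is good. So a natural sheaf is locally a flat pull-back of its value on the plane. It follows that kernels and cokernels of natural maps are natural, and so are the cohomology sheaves of derived tensor products, duals and symmetric powers. The same holds for higher direct images under a projection that forgets some factors, provided that, on the support of the sheaf, the forgotten subschemes are supported within the remaining ones.

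For a set partition $\Pi$ of $\{1,\dots,l\}$, let $\Delta_\Pi\colon X^\Pi\to X^l$ be the corresponding diagonal. A \emph{union of planes} is a finite disjoint union of copies of $\CC^2$, each with its own two-dimensional torus.

\begin{lemma}\label{struct}
Let $\cG$ be a natural sheaf on $X^l$. There are virtual representations $\rho_\Pi$ of $GL_2^\Pi$, indexed by the diagonals in the support of $\cG$, such that
$$[\cG_X]=\sum_\Pi\Delta_{\Pi*}\,\rho_\Pi(T_X)$$
for every $X$. On unions of planes this holds equivariantly.
\end{lemma}

\begin{proof}
The group $\mathrm{Aut}(\CC^2)$ is $l$-transitive, so the support is a union of diagonals. We use induction on it. Let $\Delta_\Pi$ be a component, with ideal $I$. For large $N$ the sheaf $I^N\cG$ has smaller support. Filtering by powers of $I$, we may assume that $\cG$ is a natural sheaf on $X^\Pi$ itself.

Given families $\cX_i$, $i\in\Pi$, over one base, evaluate $\cG$ on $\bigsqcup\cX_i$ and restrict to the component $\prod\cX_i$. Call the result $\cG^\sharp$. All points of this component are good for all maps of the $\cX_i$. In particular $\cG^\sharp$ is translation invariant on a product of planes, hence locally free.

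Take $\cX_i=\cX$ for all $i$. The folding map $\bigsqcup\cX\to\cX$ identifies $\cG^\sharp$ with $\cG$ on the complement of the diagonals. Let $\jmath$ be the inclusion of this complement, and let $\mathcal H$ be the sum of the images of $\cG$ and $\cG^\sharp$ in $\jmath_*\jmath^*\cG$. Then $\mathcal H$ is natural, and the maps $\cG\to\mathcal H\leftarrow\cG^\sharp$ have kernels and cokernels supported on smaller diagonals. So it remains to compute $[\cG^\sharp_X]$.

The deformation of $X\times X$ to the normal cone of the diagonal is a family over $X\times\mathbb A^1$ with a section. Pull it back to $X^\Pi\times\mathbb A^1$ along each projection, and restrict $\cG^\sharp$ to the sections. We get a vector bundle on $X^\Pi\times\mathbb A^1$. Over $1$ it is $\cG^\sharp_X$. Over $0$ it is $\rho(T_X)$, where $\rho$ is the representation of $GL_2^\Pi$ on the fibre of $\cG^\sharp$ at the origin of $(\CC^2)^\Pi$. Homotopy invariance gives $[\cG_X^\sharp]=\rho(T_X)$. On a union of planes, both equivariant classes have the same fibres at the fixed points, so they agree.
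\end{proof}

Let $\mathcal R$ be the rational representation ring of $GL_2$ with the $\theta_r$ inverted. A \emph{natural kernel} is a $\QQ$-linear combination of classes on $\xn\times\xn$ of the form $\mathrm{pr}_*(\cG\otimes\alpha)$. Here $\alpha\in\mathcal R^{\otimes j}$, and $\cG$ is a natural sheaf on $\xn\times\xn\times X^j$ supported where the two subschemes have the same support and the $j$ points lie in it. Natural kernels are closed under composition.

\begin{lemma}[Reduction]\label{red}
Let $F$ be a natural kernel.

{\rm(i)} If $F$ vanishes on all unions of planes, in localized equivariant $K$-theory, then it vanishes on every smooth projective surface.

{\rm(ii)} Let $\eps_i=1-\hbar$ on the $i$-th plane. Suppose that on all unions of planes the fixed point entries of $F$ lie in the ideal $(\eps_1^2,\eps_2^2,\dots)$ of the local ring at $(\eps_1,\eps_2,\dots)$. Then $F$ vanishes when $K_X^2=0$ in $CH_0(X)_\QQ$, and it vanishes in cohomology when $\deg K_X^2=0$.
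\end{lemma}

\begin{proof}
For a partition $\lambda$ of $n$, let $\Gamma_\lambda$ be the reduced fibre product of $\xn$ and $X^{\ell(\lambda)}$ over $X^{(n)}$. By de Cataldo and Migliorini \cite{dCM}, the diagonal of $\xn$ is rationally equivalent to $\sum c_\lambda\,\Gamma_\lambda\circ\Gamma_\lambda^t$ for some $c_\lambda\in\QQ$. So $\sum c_\lambda\,\cO_{\Gamma_\lambda}\circ\cO_{\Gamma_\lambda}^t$ is the identity plus a correspondence of lower dimension, and it is invertible. It therefore suffices to treat the classes $\cO_{\Gamma_\mu}^t\circ F\circ\cO_{\Gamma_\lambda}$ on $X^l$, where $l=\ell(\lambda)+\ell(\mu)$.

Apply Lemma \ref{struct} on $X^{l+j}$. On each diagonal that occurs, each of the last $j$ points equals one of the first $l$. So after multiplying by $\alpha$ and pushing forward, our class has the form $\sum_\Pi\Delta_{\Pi*}\rho_\Pi$ with universal $\rho_\Pi\in\mathcal R^{\otimes\Pi}$.

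Given $\Pi$, restrict to the fixed point that places its blocks in distinct planes. Only $\Pi$ and its refinements contribute, and $\Pi$ contributes $\rho_\Pi$ times a product of Euler classes $e$. In case (i), induction from the finest partition gives $\rho_\Pi=0$.

In case (ii), the Euler classes at the fixed points of $X$ and $\xn$ are units of the local ring. The same induction places $\rho_\Pi$ in the ideal $(\eps_i^2)_{i\in\Pi}$. This ideal is primary, so the inclusion holds already in $\mathcal R^{\otimes\Pi}$. On $X$, the class $(1-\hbar)^2$ has Chern character $K_X^2$.
\end{proof}

\begin{proposition}\label{nat}
The coefficients of both sides of the identities in Theorems \ref{main} and \ref{untw}{\rm(a)} are natural kernels.
\end{proposition}

\begin{proof}
Over the good locus, the Hilbert scheme of $\cX'$ is the base change of that of $\cX$ along the map of symmetric products. The space $\fM_d$ is proper over $X^{(n)}$, and it has the same base change property, together with its universal curve and its obstruction theory relative to $B$. The class $\cO^\vir$ is an alternating sum of coherent sheaves canonically attached to the obstruction theory \cite[Remark 5.4]{BF}. The twist is built from determinants and symmetric and exterior powers of canonical perfect complexes. All these constructions commute with \'etale base change and with products by a smooth base. So their direct images under $\ev$ are natural sheaves.

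The same reasoning applies to $\cZ_k$. Each $\Omega^d_{k,m}$ removes and restores $k$ points at the same place, so the support condition holds. Finally, $\nu$ involves only $\gamma_1=1-\hbar$, so $\nu$ and $\psi^j(\nu)$ are combinations of natural sheaves.
\end{proof}

\section{Stable maps and quasimaps}

In this section $Y=U^s/G$ is a smooth GIT quotient of an affine local complete intersection, with a torus action whose fixed locus on the affine quotient is a point. We need products of Hilbert schemes of the plane and the total space of $\cO_{\PP^1}(-1)^{\oplus2}$. Fix a torus equivariant representation $E$ of $G$, and twist all virtual structure sheaves by the level
$$\lambda_E=(-1)^{\rk\bR(E)}\det\bR(E)^{-1}.$$
Here $\bR$ is normalized at the point along whose evaluation map we push forward.

Let $\sS(q)$ be the two point operator defined as in the introduction, with this twist, on the spaces of stable quasimaps of \cite{CKM}. For $f\in R(G)$, let $\sV(f)$ be the vertex function with descendant $f$ \cite[\S7]{Ok}. It counts quasimaps from $\PP^1$ that are nonsingular at $\infty$, with $f$ inserted at $0$, and $q$ is the weight of $T_0^*\PP^1$.

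A rational function of $q$ is uniquely the sum of a Laurent polynomial and a \emph{principal part}, which is regular at $0$ and vanishes at $\infty$. Let $\tau(q)$ be the Laurent polynomial part of $(1-q)(\sV(1)-1)$. Statements about dependence on $q$ are always meant for each power of $Q$.

The wall-crossing theorem of Zhang and Zhou \cite[\S1.2]{ZZ} says that the genus zero permutation-equivariant potential of quasimaps at $\mathbf t$ equals that of stable maps at $\mathbf t+\tau$, up to constant and linear terms in $\mathbf t$. It holds equivariantly, and with twisting and level. Its quadratic part reads
\begin{equation}\label{ZZ}
\sS=1+\sum_{(d,m)\ne0}Q^d\,(\ev_1,\ev_2)_*\Bigl(\frac{\cO^\vir_{\fM_{0,2+m}(Y,d)}\,\lambda_E}{1-qL_1}\prod_{i=3}^{m+2}\ev_i^*\tau(L_i)\Bigr)^{\mathfrak S_m}.
\end{equation}
The sign in $\lambda_E$ is the parity of the determinant line, which matters when tails are permuted. It arises automatically if one views $\lambda_E$ as the limit of the twisting class $u^{\rk\bR(E)}\Sym^\bullet(u\bR(E))$ for $u\to\infty$.

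\begin{lemma}\label{light}
If $\tau$ does not depend on $q$, the right hand side of \eqref{ZZ} equals
$$\Sym^\bullet\Bigl(\frac\tau{1-q}\Bigr)\circ\Bigl(1+\sum_{d>0}Q^d\,\ev_*\frac{\cO^\vir_{\fM_{0,2}(Y,d)}\,\lambda_E\,\Sym^\bullet\bR(\tau)}{1-qL_1}\Bigr).$$
\end{lemma}

\begin{proof}
Let $\mathbf G_m$ be the space of genus zero stable maps to $Y\times\PP^1$ of degree $(d,1)$, with one marking constrained to lie over $0$ and $m$ further markings. Its map to the $m$-th fibre power of the universal curve of $\mathbf G_0$ is a composite of contractions of rational curves. So it pushes $\cO^\vir$ to the pull-back of $\cO^\vir_{\mathbf G_0}$. By the K\"unneth formula, for any class $\xi$ on $Y\times\PP^1$, the $\mathfrak S_m$-invariant push-forward of $\cO^\vir\prod\ev_i^*\xi$ to $\mathbf G_0$ is $\cO^\vir\Sym^m(R\varpi_*\varphi^*\xi)$.

Take $\xi=\tau\boxtimes\cO_0/(1-q)$, which restricts to $\tau$ over $0$ and to zero over $\infty$. Localize at the fixed component where all of the degree lies over $0$. This component is $\fM_{0,2+m}(Y,d)$ upstairs and $\fM_{0,2}(Y,d)$ downstairs, and in both cases the normal bundle has Euler class $1-qL_1$. (For $d=0$ the lower component is $Y$, with no normal bundle.) On it, $R\varpi_*\varphi^*\xi=\bR(\tau)+\ev_1^*\tau/(1-q)$. Multiply by $\lambda_E$ and sum over $m$.
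\end{proof}

The next lemma is standard; compare \cite[\S\S7--8]{Ok}. Let $\dagger$ denote the adjoint for the symmetric pairing $(v,w)=\chi(v\otimes w\otimes\det E^{-1})$.

\begin{lemma}\label{poly}
The operator $\sS-1$ is its own principal part, and $\sS^\dagger(1/q)\,\sS(q)=\sS(0)$. For every $f$, $\sS^{-1}\sV(f)$ is a Laurent polynomial in $q$.
\end{lemma}

\begin{proof}
The first claim is clear from the factor $1/(1-qL_1)$. Consider quasimaps from $\PP^1$ relative to $0$ and $\infty$, or relative to $\infty$ with $f$ inserted at $0$. The fixed loci of the torus of $Y$ on these spaces are proper, so the counts are Laurent polynomials in $q$. By localization on $\PP^1$ they equal $\sS^\dagger(1/q)\sS(q)$ and $\sS^\dagger(1/q)\sV(f)$. The former is finite at $0$ and $\infty$, so it is constant. Both remaining claims follow.
\end{proof}

In particular,
\begin{equation}\label{rigid}
\sV(f)=\sS\bigl(\sV(f)|_{q=\infty}\bigr)\quad\text{if $\sV(f)$ is finite at $q=0$ and $q=\infty$.}
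\end{equation}
In our examples the classes $f$ span the localized $K$-group, so the first and last claims of Lemma \ref{poly} determine $\sS$. Since $\sV$ is multiplicative for products of targets, so is $\sS$.

\section{The affine plane}

Let $Y=(\CC^2)^{[n]}$, with its ADHM presentation, and let $E=\hbar V^\vee=(\omega^{[n]})^\vee$.

\begin{proposition}\label{plane}
We have $\tau=Q\eta$ and $\sS=\prod^{\leftarrow}_{\sigma\ge0}B_\sigma(Qq^\sigma)$.
\end{proposition}

The ADHM stack has tangent class $V+\hbar V^\vee-\hbar e\,V\otimes V^\vee$. The fixed quasimaps with value $\lambda$ at $\infty$ are isolated. They are indexed by the functions $\pi\colon\lambda\to\ZZ_{\ge0}$ that increase weakly along rows and columns. Localization gives
\begin{gather}
\sV(f)(\lambda)=\sum_\pi Q^{|\pi|}\,w(\pi)\,f^\pi(\lambda),\label{vertex}\\
w(\pi)=\prod_a\prod_{j=0}^{\pi_a-1}\frac{1-\hbar q^j/x_a}{1-q^{j+1}/x_a}\ \prod_{\pi_a>\pi_b}\ \prod_{j=0}^{\pi_a-\pi_b-1}\frac{\zeta(q^{-j}x_a/x_b)}{\zeta(q^{j+1}x_b/x_a)}.\notag
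\end{gather}
The level has contributed the factor $\prod_a\prod_{j<\pi_a}(-\hbar q^j/x_a)$ to $w(\pi)$. Since $\zeta(0)=\zeta(\infty)=1$,
\begin{equation}\label{asym}
\begin{gathered}
w_0(\pi):=w(\pi)|_{q=0}=\prod_{\pi_a>0}\Bigl(1-\frac\hbar{x_a}\Bigr)\prod_{\pi_a>\pi_b}\zeta\Bigl(\frac{x_a}{x_b}\Bigr),\\
w(\pi)\sim(\hbar/q)^{|\pi|}\,w_0(\pi)\prod_{\pi_a>0}(-\kappa x_a)\qquad(q\to\infty).
\end{gathered}
\end{equation}

We need more general descendants. For $R\in\cA$ put $R^l=R\prod_a(1-\hbar/x_a)$ and $R^r=R\prod_a(1-1/x_a)$. Let $\cF\subset\cA$ be the span of the products $R_1^l*R_2^r$. For $f\in\cF$ define $\sV(f)$ by \eqref{vertex}, and let $\rho(f)$ be its constant term $\lambda\mapsto f(\lambda)$. Then
\begin{equation}\label{rho}
\rho(R^l*f)=R\,\rho(f),\qquad\rho(f*R^r)=0\quad\text{if $R$ has at least one variable.}
\end{equation}
The second identity holds because every contributing ordering ends with the box of weight $1$.

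\begin{lemma}\label{polyF}
For $f\in\cF$, $\sS^{-1}\sV(f)$ is a Laurent polynomial in $q$.
\end{lemma}

\begin{proof}
We may assume that $f=g_1^l*\dots*g_s^l*g_{s+1}^r*\dots*g_n^r$, with monomials $g_a$ in one variable. Consider the stack of ADHM data $(A_1,A_2,i,j)$ with a complete flag $V_\bullet$, invariant under $A_1$ and $A_2$, such that $\operatorname{im}i\subset V_s\subset\ker j$. Impose the ADHM equation in the Borel subalgebra. This stack is quasi-smooth, and proper over the ADHM stack.

Evaluation at $0$, from the quasimap space to the ADHM stack, is quasi-smooth, because a quasimap lands generically in the smooth locus. So the fibre product is quasi-smooth and proper over the quasimap space. Insert $\prod g_a(V_a/V_{a-1})$ on it and repeat the proof of Lemma \ref{poly}.

At the fixed quasimap $\pi$, the fibre over $0$ has the distinct weights $x_aq^{-\pi_a}$. The fixed flags are thus isolated, and they are the orderings that contribute to $f^\pi(\lambda)$. A flag multiplies $w(\pi)$ by $\prod_{a<b}\zeta(x_a/x_b)\prod_{a\le s}(1-\kappa x_a)\prod_{b>s}(1-1/x_b)$, evaluated at these weights. After a monomial change in the $g_a$, the sum over flags is $w(\pi)f^\pi(\lambda)$.
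\end{proof}

Define the \emph{window} $W_\sigma\subset\cF$ by requiring, for all $k$,
$$f^{1_k}=O(q^{k\sigma})\quad(q\to0),\qquad f^{1_k}=O(q^{k(\sigma+1)})\quad(q\to\infty).$$
For $f\in W_\sigma$ put
$$\delta_0f=\sum_{k\ge0}\lim_{q\to0}q^{-k\sigma}f^{1_k},\qquad\delta_\infty f=\sum_{k\ge0}(-x_1)\cdots(-x_k)\lim_{q\to\infty}q^{-k(\sigma+1)}f^{1_k}.$$
We view the $k$-th terms as tensors, separating the first $k$ variables from the rest. They lie in $\cA\otimes\cF$, as one sees by expanding the factors $\zeta$ between the two groups in a shuffle product of functions of one variable.

The window conditions are linear inequalities on the exponents of the Laurent polynomial $f\prod_{a\ne b}(x_a-\kappa x_b)$. So when several groups of variables go to $0$ or $\infty$ at different speeds, the bounds add up, and the leading coefficient can be found by successive limits in any order. Consequently $\delta_0$ and $\delta_\infty$ are commuting coactions $W_\sigma\to\cB_\sigma\otimes W_\sigma$.

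Write $p_k=p_{k,k\sigma}$ for $k\sigma\in\ZZ$. By (N1), $\delta_0=\exp\sum p_k\otimes\partial^0_k$ and $\delta_\infty=\exp\sum p_k\otimes\partial_k^\infty$, for commuting operators $\partial_k^0,\partial^\infty_k$ that lower the number of variables. Let $W^\circ_\sigma$ be their common kernel. The operators $a_kf=p_k^l*f$ and $b_kf=f*p_k^r$ preserve $W_\sigma$ and commute with each other.

Fix $n$. The part of $W_\sigma$ in at most $n$ variables changes only at the \emph{walls}, which are the fractions with denominator at most $n$. Let $\sigma\pm$ denote the chambers next to a wall $\sigma$. Then $W_{\sigma+}=\bigcap\ker\partial_k^0$ and $W_{\sigma-}=\bigcap\ker\partial_k^\infty$ inside $W_\sigma$.

\begin{lemma}\label{window}
The space $W_\sigma$ is generated from $W^\circ_\sigma$ by the $a_k$ and $b_k$, and $\rho$ maps it onto $\bigoplus K_n$.
\end{lemma}

\begin{proof}
Since $p_k$ is primitive and $\zeta(0)=\zeta(\infty)=1$,
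$$[\partial^0_k,a_j]=[\partial_k^0,b_j]=[\partial^\infty_k,b_j]=\delta_{kj},\qquad[\partial_k^\infty,a_j]=\hbar^k\delta_{kj}.$$
As $\hbar^k\ne1$, these operators form a nondegenerate Heisenberg algebra whose annihilators act locally nilpotently. The first claim follows.

The operators $a_k-b_k$ preserve $W_{\sigma+}$, and the operators $a_k-\hbar^kb_k$ preserve $W_{\sigma-}$. By \eqref{rho}, $\rho(W_{\sigma-})=\rho(W_\sigma)=\rho(W_{\sigma+})$. So the image does not depend on $\sigma$. For $\sigma=0$ it contains the monomials in the $P_{k,0}$ applied to the vacuum. These are independent by (N3), so they form a basis.
\end{proof}

\begin{lemma}\label{limits}
Let $f=\prod_{k\in\alpha}a_k\prod_{k\in\beta}b_k\cdot g$, with $g\in W_\sigma^\circ$ and multisets $\alpha,\beta$. With $z=Qq^\sigma$ held fixed,
$$\lim_{q\to0}\sV(f)=z^{|\beta|}\prod_{k\in\alpha\sqcup\beta}\frac{p_k}{1-z^k}\cdot\rho(g),\qquad\lim_{q\to\infty}\sV(f)=z^{|\beta|}\prod_{k\in\alpha\sqcup\beta}\frac{p_k}{1-\hbar^kz^k}\cdot\rho(g),$$
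where $|\beta|$ is the sum of the elements of $\beta$. Moreover, the first limit equals $\rho(f)$ for all $f\in W_{\sigma+}$, and the second equals $\rho(f)$ for all $f\in W_{\sigma-}$.
\end{lemma}

\begin{proof}
As $q\to0$, the function $q^{-\sigma|\pi|}f^\pi$ tends to a component of the iterated coaction $\delta_0$, with one tensor factor for each level set of $\pi$. This limit commutes with evaluation on $\lambda$, since the factors $\zeta$ between different levels are regular there. By \eqref{asym}, summing a tensor $\cdots\otimes R_2\otimes R_1\otimes f_0$ over $\pi$ with weights $w_0(\pi)$ gives $\rho(\cdots*R_2^l*R_1^l*f_0)$. Each box of level $j$ also carries the factor $z^j$. So the limit is obtained from $\delta_0f$ by substituting $\sum_{j\ge1}z^{jk}a_k$ for $p_k$ and applying $\rho$. The effect is
$$a_k\mapsto\frac{a_k}{1-z^k},\qquad b_k\mapsto\frac{z^ka_k}{1-z^k}.$$

As $q\to\infty$ we use $\delta_\infty$. By \eqref{asym}, a box of level $j\ge1$ now carries the factor $\kappa(\hbar z)^j$. So $p_k$ is replaced by $z^ka_k/(1-\hbar^kz^k)$. The effect is
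$$a_k\mapsto\frac{a_k}{1-\hbar^kz^k},\qquad b_k\mapsto\frac{z^ka_k}{1-\hbar^kz^k}.$$
On $W_{\sigma+}$ and $W_{\sigma-}$ the respective coaction is trivial, which gives the last claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{plane}]
By \eqref{asym}, only $|\pi|=1$ contributes to $\tau$, and
$$\tau(\lambda)=Q\sum_{b\ \mathrm{removable}}x_b\,\Phi_{\lambda\setminus b}(x_b).$$
The form $\Phi_\lambda(x)\,dx$ has residue $-e\,x_b\Phi_{\lambda\setminus b}(x_b)/(1-\kappa)$ at $x_b$. Its only other residues are $-\hbar$ at $0$ and $\hbar(1-eV)$ at $\infty$. Hence $\tau=Q(1-\hbar)V=Q\eta$.

For each chamber choose a linear section of $\rho$ on its window, and compose it with $\sV$. This gives operators $\sS_{\sigma\pm}=1+O(Q)$ on $K_n$. By Lemmas \ref{polyF} and \ref{limits} and the argument for \eqref{rigid}, we have $\sS_{0-}=\sS$.

Fix a wall $\sigma$ and hold $z=Qq^\sigma$ fixed. For $f\in W_\sigma$, each $z$-coefficient of $\sS_{\sigma\pm}^{-1}\sV(f)$ is a finite sum of powers of $q$, by Lemma \ref{polyF}. It is bounded at $0$ and $\infty$, so it is constant. In particular
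\begin{equation}\label{cross}
\sS_{\sigma-}=\sS_{\sigma+}\,C_\sigma(z)
\end{equation}
for a power series $C_\sigma$. By Lemma \ref{limits}, $\sS_{\sigma-}$ tends to $C_\sigma$ at $q=0$ and to $1$ at $q=\infty$. Therefore $\lim_{q\to0}\sV(f)=C_\sigma\lim_{q\to\infty}\sV(f)$. So the vectors $\prod_{k\in\alpha}P_{k,k\sigma}\cdot\rho(g)$ with $g\in W_\sigma^\circ$, which span $K_n$, are eigenvectors of $C_\sigma$ with eigenvalues
\begin{equation}\label{eigen}
\prod_{k\in\alpha}\frac{1-\hbar^kz^k}{1-z^k}.
\end{equation}

The coefficient of $Q^d$ in $\sS_{\sigma\pm}$ is $O(q^{d\sigma})$ at both ends. Iterating \eqref{cross} towards $\sigma=+\infty$ and towards $\sigma=-\infty$ gives the following expansions, at $q=0$ and $q=\infty$ respectively:
$$\sS=\prod^\leftarrow_{\sigma\ge0}C_\sigma(Qq^\sigma),\qquad\sS^{-1}=\prod^\leftarrow_{\sigma<0}C_\sigma(Qq^\sigma).$$
Insert them into the identity $\sS^\dagger(q)=\sS(0)\,\sS(1/q)^{-1}$ of Lemma \ref{poly}. We get
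$$\prod_{\sigma\ge0}^\rightarrow C_\sigma^\dagger(Qq^\sigma)=\prod^\rightarrow_{\sigma\ge0}C_{-\sigma}(Qq^\sigma).$$
A factorization by slopes is unique, by induction on the degree in $Q$. Hence $C_\sigma^\dagger=C_{-\sigma}$. By \eqref{eigen}, $\rho(g)$ is then orthogonal, for $(\cdot,\cdot)$, to the image of each $P_{k,-k\sigma}$.

Inverting $t_1,t_2$ and all the $x_a$ preserves $\zeta(x_a/x_b)$. So by (N1) it takes $p_{k,m}$ to a multiple of $p_{k,-m}$. It also multiplies $1-\hbar/x$ by $-\kappa x$. By (N2), $\det E\otimes(P_{k,m}v)^\vee$ therefore lies in the image of $P_{k,-m}$. It follows that $\chi\bigl((P_{k,k\sigma}v)^\vee\otimes\rho(g)\bigr)=0$ for all $v$, that is, $P^*_{k,k\sigma}\rho(g)=0$.

Now $\Omega^0_{k,m}=e\gamma_rP_{k,m}P^*_{k,m}$, and (N3) shows that $B_\sigma(z)$ acts on the same spanning vectors with the eigenvalues \eqref{eigen}. Thus $C_\sigma=B_\sigma$.
\end{proof}

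\section{General surfaces and applications}

\subsection{General surfaces}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{nat} and Lemma \ref{red}(i), we may assume that $X$ is a union of planes. Each component of $\xn$ is then a product of Hilbert schemes of the plane. The operators $\sS$ and $B_\sigma$ are the tensor products of those of the factors. By \eqref{asym}, $\tau$ comes only from total degree one, so it is the sum of the classes $\tau$ of the factors. Hence Proposition \ref{plane} holds for $X$. The theorem follows from \eqref{ZZ} and Lemma \ref{light}.
\end{proof}

\begin{corollary}\label{qde}
The operator $\Psi(Q)=\Sym^\bullet\bigl(Q\eta/(1-q)\bigr)\circ S$ satisfies
$$\cO(1)\,\Psi(Q)=\Psi(qQ)\,\mathsf M(Q),\qquad\mathsf M(Q)=\cO(1)\prod^\leftarrow_{0\le\sigma<1}B_\sigma(Qq^\sigma).$$
On $\xn$ only the slopes with denominator at most $n$ contribute, and $\mathsf M$ is a rational function of $Q$ and $q$.
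\end{corollary}

\begin{proof}
By \eqref{conj}, $\cO(-1)\Psi(qQ)\cO(1)=\prod^\leftarrow_{\sigma\ge1}B_\sigma(Qq^\sigma)$.
\end{proof}

\subsection{Application to the cohomological invariants}

\begin{corollary}\label{coh}
Formula \eqref{LL} holds for every smooth projective surface.
\end{corollary}

\begin{proof}
The class $\eta$ has rank zero, and $c_1(\eta)$ acts as $-\sum_k\fa_{-k}\fa_k(\Delta_*K_X)$. By Theorem \ref{main} and \eqref{lead}, $S-1$ has dimension $2n-1$, with leading term
$$\sum_{k,j>0}\frac{Q^j-Q^{kj}}{1-q^j}\,\fa_{-k}\fa_k(\Delta_*K_X).$$
The coefficient of $1/(1-q)$ in its Laurent expansion at $q=1$ is the right hand side of \eqref{LL}.

We compute the same coefficient by the virtual Kawasaki formula \cite{To,RS}, which is a sum over the components of the inertia stack of $\fM_d$. The identity component gives the left hand side of \eqref{LL}. Another component has a pole at $q=1$ only if its automorphism $g$ acts trivially on $L_1$.

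As in \cite{GT}, describe such a component by the quotient by $g$ of a general equivariant deformation of the domain curve. Suppose this quotient has $u\ge1$ nodes and $b$ unmarked smooth branch points. The virtual dimension is then $2n-1+b-u$. The irreducible component containing $p_1$ has no branch point. Any other irreducible component has none or two, and in the latter case one of them is its node towards $p_1$. So $b\le u$. If $b=u$, then $\ev$ factors through the flat map that forgets a branch point on an end component, and the virtual class is pulled back along this map. So its push-forward is zero. In either case nothing is contributed in dimension $2n-1$.
\end{proof}

\subsection{Application to the untwisted invariants}

\begin{proof}[Proof of Theorem \ref{untw}{\rm(a)}]
We first work on the plane, in the local ring at $\eps=1-\hbar$, modulo $\eps^2$.

\smallskip\emph{Step 1: the vertex.}
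The factors of $w(\pi)$ that involve $q$ are units. The rest is $w_0(\pi)$, which is a product of factors $F(\lambda/\mu)=\prod_{b\in\lambda/\mu}\Phi_\mu(x_b)$, one for each positive level. By \eqref{Phi}, the order of $F(\lambda/\mu)$ in $\eps$ is the number of boxes of $\lambda/\mu$ on the diagonals of addable boxes of $\mu$, minus the number on the diagonals of removable boxes. Summation by parts identifies this with the number of particles of the Maya diagram of $\mu$ that are absent from that of $\lambda$; compare \cite{MNOP}. So besides $\pi=0$, only the functions equal to a constant $d$ on a rim hook $\lambda/\mu$ and to zero on $\mu$ survive.

Let the hook have $k$ boxes, let $f$ be a symmetric Laurent polynomial, and put $p=q^d$. The product $w(\pi)$ telescopes, and the term of \eqref{vertex} is $Q^{kd}$ times
$$\frac{F(\lambda/\mu)\,f(x_\mu,\,x_{\lambda/\mu}/p)}{\prod_{b\in\lambda/\mu}\Phi_\mu(x_b/p)}.$$
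The denominator has simple zeros, at the values of $p$ for which the shifted hook has the weights of a rim hook $\lambda'/\mu$. So the principal part is
\begin{equation}\label{pp}
\sum_{\lambda'}\frac{c_{\lambda\mu\lambda'}\,f(\lambda')}{1-p\,s_{\lambda\mu\lambda'}},
\end{equation}
where $c$ and $s$ do not depend on $d$ or $f$. By \eqref{Phi}, $c_{\lambda\mu\lambda}=\eps$ and $s_{\lambda\mu\lambda}=1$.

By Lemma \ref{poly}, $(\sS-1)\rho(f)$ is the principal part of $\sV(f)$. By Proposition \ref{plane}, $\sS-1=\sum_{k,d>0}Q^{kd}\sum_{m\ge0}q^{md}\Omega^0_{k,m}$. Induction on $k$ shows that the $(\lambda,\lambda')$ entry of $\Omega^0_{k,m}$ is $\sum_\mu c_{\lambda\mu\lambda'}s_{\lambda\mu\lambda'}^m$ for $m\ge0$, and \eqref{conj} extends this to all $m$. This entry is itself a sum over intermediate partitions $\mu$, and by (N4) the two sums agree term by term. Indeed, for $\lambda\neq\lambda'$ each has at most one term, and for $\lambda=\lambda'$ all terms of each sum are equal.

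Removing the level multiplies the term of the hook by $(-1)^{kd}q^{-k\binom d2}\prod_{b\in\lambda/\mu}x_b^d$. The last factor turns $P_{k,m}$ into $P_{k,m-kd}$. Taking principal parts again, using \eqref{pp}, we find that the quasimap operator for $E=0$ is $1+A$. Its expansion at $q=\infty$ is obtained by replacing $\sum_{m\ge k(d-1)/2}$ with $-\sum_{m<k(d-1)/2}$.

\smallskip\emph{Step 2: stable maps.}
Apply \eqref{ZZ} with $E=0$. Now $\tau(q)$ is divisible by $\eps$. In positive degree so is $\cO^\vir$, because the symplectic form gives a surjective cosection of weight $\hbar$ \cite{KL}. So only the terms with $m=0$ or $d=0$ survive.

For $d=0$, write the $\mathfrak S_m$-invariant part as an average of traces. A permutation with $c$ cycles contributes a multiple of $\eps^c$. An $m$-cycle has isolated fixed points on $\overline M_{0,2+m}$, and at each of them its trace on $\prod\tau(L_i)$ is $\psi^m(\tau(1))$. By the Lefschetz formula we may replace $\tau(L_i)$ with $\tau(1)$. The degree zero part of Lemma \ref{light} then gives
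$$S^0=1+A-\sum_{j>0}\frac{\psi^j(\tau(1))}{j(1-q^j)}.$$
By the string equation, $S^0(\cO)=\cO+O(q^{-2})$ at $q=\infty$. The exponent $md-k\binom d2$ equals $-1$ only for $(d,m)=(1,-1)$ and $(d,m)=(2,(k-1)/2)$. Hence $\tau(1)=\nu$, and the formula holds on the plane modulo $\eps^2$.

\smallskip\emph{Step 3: general surfaces.}
On a union of planes the right hand side of the formula is the tensor product of its values on the planes. So is $S^0$, by Behrend's argument \cite{Be} applied to the spaces $\mathbf G_0$ of Lemma \ref{light}. Namely, the map $\mathbf G_0(Y_1\times Y_2)\to\mathbf G_0(Y_1)\times\mathbf G_0(Y_2)$ is the base change, compatibly with obstruction theories, of the corresponding map between stacks of degree-weighted domain curves. The latter is a proper birational map of Deligne-Mumford type between smooth stacks, so it pushes $\cO$ to $\cO$. Hence $\cO^\vir$ pushes forward to $\cO^\vir\boxtimes\cO^\vir$, and localization over $0\in\PP^1$ gives the claim. The formula now follows from Proposition \ref{nat} and Lemma \ref{red}(ii).

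At $q=0$ the terms of $A$ are $(-Q)^{kd}\Omega^d_{k,k(d-1)/2}$ with $k\le n$. Replacing $d$ by $d+2$ tensors both of its correspondences with $\cL_1\cdots\cL_k$. Line bundles are unipotent in $K$-theory, so these operators are polynomial in $d$ for each parity of $d$. The class $\nu$ is a polynomial in $Q$ with coefficients of rank zero, and $\psi^j(\alpha)/j$ is polynomial in $j$ when $\rk\alpha=0$. The exponential is a finite sum, since every term lowers dimension. So $S^0|_{q=0}$ is rational.
\end{proof}

\begin{proof}[Proof of Theorem \ref{untw}{\rm(b)}]
The divisor $D$ is a $\PP^1$-bundle over $X$ with normal bundle $\hbar\,\Omega_{D/X}$, and $\fM_d$ is the smooth space of stable maps to its fibres. So the invariant is $\chi(X,c_d(\kappa))$, where
$$c_d(y)=\chi\Bigl(\fM_{0,2}(\PP^1,d),\ \Lambda_{-y}(R^1\varpi_*\varphi^*\Omega_{\PP^1})^\vee\prod_{i=1,2}\ev_i^*(1-yT_{\PP^1})\Bigr).$$
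The coefficients of $c_d$ are representations of $PGL_2$. The surjection $R^1\varpi_*\varphi^*\Omega_{\PP^1}\to\cO$ shows that $c_d$ is divisible by $\epsilon=1-y$. The bundles on $X$ associated with representations of $PGL_2$ have $c_1=0$, so we may replace them by their ranks. Since $\chi(1-\kappa)=0$ and $\chi((1-\kappa)^2)=K_X^2$, we need the coefficient of $\epsilon^2$ in $c_d$.

In $K(\PP^1)$ put $u=\cO(-1)$ and $h=1-u$. Then $\Omega_{\PP^1}=2u-1$ and $1-yT_{\PP^1}=\epsilon-2yh$. Thus
$$c_d=\epsilon\,\langle\epsilon-2yh,\ \epsilon-2yh\rangle_d,$$
where the brackets are the untwisted invariants of $Y=\cO(-1)^{\oplus2}$ with fibre weight $y^{-1}$. Apply Section 4 to $Y$ with $E=u+u^{-1}$. This class equals $2$ on $Y$, so $\lambda_E$ is trivial on stable maps. We have
$$\sV(f)=\sum_{d\ge0}(Qq)^d\,f(uq^d)\prod_{j=0}^{d-1}\Bigl(\frac{uq^j-y}{1-uq^{j+1}}\Bigr)^2,\qquad\tau=-Q\mathbf e,$$
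where $\mathbf e=(1-y/u)^2=\epsilon^2-2y\epsilon h$ is the Euler class of the zero section. For $f=1$ and $f=u$, \eqref{rigid} shows that $\sS(0)$ fixes $1$ and sends $u\bigl(1+\mathbf eQ/(1-Q)\bigr)$ to $u$. Hence
$$\sS(0)h=\frac{Q\epsilon^2+(1-Q)h}{1-Qy^2}.$$
Let $\langle\ ,\ \rangle'$ denote the invariants twisted by $\Sym^\bullet\bR(\tau)$. Taking ranks in Lemma \ref{light} gives
$$\sum_{d>0}Q^d\langle h,1\rangle'_d=\frac Q{(1-Q)(1-Qy^2)},\qquad\sum_{d>0}Q^d\langle h,h\rangle_d'=\frac Q{1-Qy^2}+O(\epsilon^2).$$
Since $\bR(1)=0$, the twist is $1+2\epsilon\sum_{k>0}Q^k\psi^k\bR(h)+O(\epsilon^2)$.

We claim that at $y=1$ the invariant $\langle h,h\rangle_d$ with $\psi^k\bR(h)$ inserted equals $\gcd(k,d)$. We localize on $\PP^1$ with Manin's choice of weights \cite{Ma}: one copy of $\cO(-1)$ has trivial weight at $0$, and the other has trivial weight at $\infty$. Lift the two insertions $h$ to the points $0$ and $\infty$. If a vertex on the path between the two markings has at least two edges, the obstruction bundle contains a trivial line, and the contribution vanishes.

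Only the totally ramified cover remains. Its tangent and obstruction spaces both have the weights $s^j$, $0<|j|<d$, where $s$ is the weight of a coordinate on the domain. So they cancel. The automorphism group $\mu_d$ acts on $\bR(h)$ by the regular representation, and $\psi^k$ of the regular representation has $\gcd(k,d)$ invariants. This proves the claim.

It follows that $\langle h,1\rangle_d=d+O(\epsilon)$ and
$$\langle h,h\rangle_d=1-2(d-1)\epsilon-2\epsilon\sum_{k=1}^{d-1}\gcd(k,d-k)+O(\epsilon^2).$$
Therefore $c_d=4\epsilon-4\epsilon^2\bigl(d+2G(d)\bigr)+O(\epsilon^3)$, where $G(d)=\sum_{k=1}^d\gcd(k,d)$. This is the stated formula.

If $\sum G(d)Q^d$ were rational, then $G$, being integral and of polynomial growth, would be a quasi-polynomial of some period $N$ for large $d$. But $G(d)=2d-1$ for prime $d$, and $G(d)>2d-1$ for composite $d$. The class of $1$ modulo $N$ contains infinitely many numbers of each kind, which is a contradiction.
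\end{proof}

\end{document}
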